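\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\codim}{\operatorname{codim}}

\title[Generic Torelli for complete intersections]{On the Generic Torelli Problem for Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
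The generic Torelli problem asks whether a very general member of a family of projective manifolds can be recovered from the Hodge structure on its middle cohomology. For each $n$, we solve this problem for all but finitely many multidegrees of complete intersections of dimension at least $2$ in $\PP^n$. It is enough that one of the defining equations have large degree, with no condition on the others. The Hodge structure may be taken with rational coefficients and without its polarization. The proof recovers the linear forms on $\PP^n$ from the first order variation of the holomorphic top forms. A dimension count in the Jacobian module takes the place of the symmetrizer lemma.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $Y\subset\PP^n$ be a smooth complex complete intersection of dimension $m=n-r\geq2$, cut out by $r\geq1$ forms of degrees
$$2\leq d_1\leq\cdots\leq d_r=d.$$
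By the Lefschetz theorem, the only Hodge structure of $Y$ that can vary is the primitive middle cohomology. One would like to know whether it remembers the equations. Put $S=\C[x_0,\dots,x_n]$ and $V=\bigoplus_iS_{d_i}$. Let $B\subset V$ be the open set of those $f=(f_1,\dots,f_r)$ which define a smooth complete intersection $Y_f$. A point of $B$ is \emph{very general} if it avoids a suitable countable union of proper Zariski closed subsets.

\begin{defn}
We say that generic Torelli holds for $(n;d_1,\dots,d_r)$ if the following is true for very general $f\in B$ and every $f'\in B$. Whenever the rational Hodge structures $H^m(Y_f,\Q)_{prim}$ and $H^m(Y_{f'},\Q)_{prim}$ are isomorphic, $Y_f$ and $Y_{f'}$ are projectively equivalent.
\end{defn}

This is the formulation used in \cite{Vo}. It is stronger than the classical one, in which the isomorphism is integral and respects the polarization. For hypersurfaces the basic result is due to Donagi.

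\begin{thm}[\cite{Do}; see also \cite{Vo}]
For $r=1$ and $(n,d)\neq(3,3)$, generic Torelli holds except possibly when $d$ divides $n+1$, when $d=4$ and $n\equiv1\bmod4$, or when $d=6$ and $n\equiv2\bmod6$.
\end{thm}

Cox and Green \cite{CG} settled the last series. Voisin \cite{Vo} treated the first for large $d$ and the second for large $n$. Recently Kim and Tenie \cite{KT} extended Donagi's method to hypersurfaces with one node. In particular, in a given $\PP^n$ every sufficiently large degree is covered.

Much less is known in higher codimension. The infinitesimal Torelli theorem was proved by Peters \cite{Pe} and Usui \cite{Us} when the canonical bundle is ample, and more generally by Flenner \cite{Fl}. Javanpeykar and Loughran \cite{JL} deduced that, apart from a few types, only finitely many complete intersections of a given type share a polarized integral Hodge structure. The closest results to ours are those of Terasoma \cite{Te} and Konno \cite{Ko}, who introduced Jacobian rings for complete intersections. Terasoma proved a generic Torelli theorem for equations of equal degree, and Konno treated further multidegrees, both under numerical hypotheses. Green \cite{Gr} treated sufficiently ample hypersurfaces in a fixed variety with very ample canonical bundle. As far as we know, there has been no theorem covering all large multidegrees, even for surfaces of codimension two.

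The usual route is Donagi's symmetrizer lemma. From the multiplication between two graded pieces of the Jacobian ring, it produces the piece whose degree is their difference. So it only reaches degrees in the group generated by the degrees one starts with. For example, if $n$ is odd and all the $d_i$ are even, it never reaches the linear forms.

In this paper we find the linear forms by counting dimensions. We will prove

\begin{thm}\label{main}
For each $n\geq3$ there is a number $d_0(n)$ such that generic Torelli holds for $(n;d_1,\dots,d_r)$ whenever $1\leq r\leq n-2$ and $d_r\geq d_0(n)$. In particular, it holds for all but finitely many multidegrees of complete intersections of dimension at least $2$ in $\PP^n$.
\end{thm}

Only a small part of the variation of Hodge structure is needed. The derivative of the period map at $f$ gives a linear map
$$\mu_f:V\to\Hom\big(H^{m,0}(Y_f),H^{m-1,1}(Y_f)_{prim}\big),$$
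whose image we denote by $\cT_f$.

\begin{thm}\label{variational}
Let $d_r\geq d_0(n)$, let $f\in B$ be very general, and let $f'\in B$ be arbitrary. Suppose there are linear isomorphisms
$$\alpha:H^{m,0}(Y_{f'})\to H^{m,0}(Y_f),\qquad \chi:H^{m-1,1}(Y_{f'})_{prim}\to H^{m-1,1}(Y_f)_{prim}$$
such that $\cT_f\subset\chi\,\cT_{f'}\,\alpha^{-1}$. Then $Y_f$ and $Y_{f'}$ are projectively equivalent.
\end{thm}

For the classical period map we obtain

\begin{cor}\label{degree-one}
Let $d_r\geq d_0(n)$. There is a dense Zariski open set $B^0\subset B$ with the following property. If $f\in B^0$ and $f'\in B$ have isomorphic polarized integral Hodge structures on primitive middle cohomology, then $Y_f$ and $Y_{f'}$ are projectively equivalent. Thus the period map on the moduli space has degree one onto its image.
\end{cor}

Here is the plan of the proof. In large degree, the multiples of a linear form fill almost all of $H^{m,0}(Y_{f'})$, and almost all of the space of first order deformations. Transport these subspaces to $Y_f$. They are so large that the transported data must come from a tuple of forms $g_0,\dots,g_n$ of small degree on $Y_f$. A second count shows that the $g_a$ are linear, and then they give the projective equivalence. The relation we exploit is Donagi's symmetrizer relation. The subspaces of multiples of a linear form were used by Voisin \cite{Vo} to study the rigidity of polynomial structures on Jacobian rings.

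The bound $d_0(n)$ which comes out of the proof is very large. We make no claim about equations of bounded degree as $n$ grows, nor about injectivity of the period map at special points.

\section{Periods and the Jacobian module}

We begin with the algebraic description of $\mu_f$. Fix $f\in B$, and put
$$Y=Y_f,\qquad R=S/(f_1,\dots,f_r),\qquad \kappa=\sum_id_i-n-1.$$
The ring $R$ is a normal Cohen--Macaulay domain of dimension $m+1$. We have $R_k=H^0(\cO_Y(k))$, $H^i(\cO_Y(k))=0$ for $0<i<m$, and $\omega_Y\cong\cO_Y(\kappa)$. We always take $d$ large enough that $\kappa>2$.

Let $F=\bigoplus_iS(d_i)$, with basis $y_1,\dots,y_r$ where $\deg y_i=-d_i$. Thus $V=F_0$. Put $N=F\otimes_SR$. A \emph{vector field of degree $k$} is an expression $\xi=\sum_a\xi^a\partial/\partial x_a$ with $\xi^a\in R_{k+1}$. It defines an element
$$\xi f=\sum_i\xi(f_i)\,y_i\in N_k.$$
The Euler field $\xi_0=\sum_ax_a\partial/\partial x_a$ satisfies $\xi_0f=0$.

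\begin{defn}
Let $J\subset N$ be the graded submodule spanned by the elements $\xi f$. The Jacobian module of $f$ is $M=N/J$.
\end{defn}

The objects attached to a second point $f'\in B$ will be marked with a prime.

Let $G$ be the connected group generated by $GL_{n+1}$ and the degree $0$ automorphisms of the $S$-module $F$. It acts on $V$, and two points of $B$ in the same orbit define projectively equivalent varieties. Its Lie algebra $\fg$ is spanned by the linear vector fields and the degree $0$ endomorphisms of $F$. Hence
\begin{equation}\label{coinvariants}
M_0=V/\fg f.
\end{equation}

The next two lemmas are standard. Both use the sequences
\begin{gather*}
0\to\cO_Y\to\cO_Y(1)^{n+1}\to T_{\PP^n}|_Y\to0,\\
0\to T_Y\to T_{\PP^n}|_Y\to\bigoplus_i\cO_Y(d_i)\to0.
\end{gather*}
Since $H^1(\cO_Y(k))=0$, the first gives $H^0(T_{\PP^n}|_Y(k))=R_{k+1}^{n+1}/R_k$. So the connecting map of the second induces an injection
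$$\delta:M_k\hookrightarrow H^1(T_Y(k)).$$

\begin{lem}\label{periods}
The map $\mu_f$ factors through $M_0$. Under the identifications $H^{m,0}(Y)=R_\kappa$ and $H^{m-1,1}(Y)=H^1(T_Y(\kappa))$, we have, up to a fixed nonzero constant,
$$\mu_f(t)(\omega)=\delta(\omega t)\qquad(t\in M_0,\ \omega\in R_\kappa).$$
\end{lem}
\begin{proof}
The Kodaira--Spencer class of $t$ is $\delta(t)$. By Griffiths' theorem, the derivative of the period map is cup product with this class \cite[Chapter 10]{Vbook}. Finally, $\delta$ commutes with multiplication by $\omega$.
\end{proof}

\begin{lem}\label{koszul}
For $k<\kappa$, the dimension of $M_k$ does not depend on $f\in B$. For $k<\kappa-3$, the Koszul sequence
$$0\to M_k\to M_{k+1}^{\,n+1}\to M_{k+2}^{\binom{n+1}2}$$
of $x_0,\dots,x_n$ is exact.
\end{lem}
\begin{proof}
Let $k<\kappa$. We have $T_Y(k)\cong\Omega_Y^{m-1}(k-\kappa)$, so $H^0(T_Y(k))=0$ by Akizuki--Nakano vanishing. Hence
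$$0\to R_k\to R_{k+1}^{n+1}\to N_k\to M_k\to0$$
is exact, which gives the first assertion.

The group $H^1(T_{\PP^n}|_Y(k))$ is the kernel of $H^2(\cO_Y(k))\to H^2(\cO_Y(k+1))^{n+1}$. It clearly vanishes if $m>2$. If $m=2$ it vanishes too, because the dual map $R_{\kappa-k-1}^{n+1}\to R_{\kappa-k}$ is onto. Therefore $M_k=H^1(T_Y(k))$.

Now let $k<\kappa-3$. The Koszul complex $\wedge^p\C^{n+1}\otimes T_Y(k+p)$ is exact, so its hypercohomology spectral sequence converges to zero. We need $E_2^{p,1}=0$ for $p=0,1$. No differential enters these terms. The only one that leaves them lands in a subquotient of $\wedge^{p+2}\C^{n+1}\otimes H^0(T_Y(k+p+2))=0$.
\end{proof}

The following is the Mather--Yau argument \cite{MY}, as used by Donagi.

\begin{lem}\label{mather}
If $f,\tilde f\in V$ and $\fg f=\fg\tilde f$, then $\tilde f\in Gf$.
\end{lem}
\begin{proof}
The set $\Lambda=\{u\in V:\fg u=\fg f\}$ is open in the linear space $\{u:\fg u\subset\fg f\}$. This space is contained in $\fg f$, since $\fg$ contains the identity. So $\Lambda$ is irreducible, and the action map $G\times\Lambda\to V$ has constant rank $\dim\fg f$. The closure of its image is therefore irreducible of that dimension. Every orbit through $\Lambda$ has the same dimension, hence is dense and open in this closure. So there is only one such orbit.
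\end{proof}

We can now say what has to be extracted from the periods.

\begin{prop}\label{reconstruction}
Let $f,f'\in B$, and let $\beta:M'_0\to M_0$ be a linear isomorphism. Suppose there is a basis $g_0,\dots,g_n$ of $S_1$ such that
$$g_a\,\beta(x_bt)=g_b\,\beta(x_at)\quad\text{in }M_1$$
for all $a,b$ and all $t\in M'_{-1}$. Then $Y_f$ and $Y_{f'}$ are projectively equivalent.
\end{prop}
\begin{proof}
After a linear change of coordinates applied to $f$, we may assume $g_a=x_a$. Starting from $\beta_0=\beta$, we construct isomorphisms $\beta_k:M'_k\to M_k$ for $k<0$ such that
\begin{equation}\label{descend}
x_a\beta_k(t)=\beta_{k+1}(x_at)\qquad(0\leq a\leq n).
\end{equation}
For $t\in M'_k$ we have $x_a\beta_{k+1}(x_bt)=x_b\beta_{k+1}(x_at)$. This is the hypothesis if $k=-1$. If $k<-1$, both sides equal $\beta_{k+2}(x_ax_bt)$. By Lemma \ref{koszul} there is a unique $\beta_k(t)$ satisfying \eqref{descend}. The same lemma, applied to $f'$, shows that $\beta_k$ is injective, and it is then bijective by dimension.

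Choose a degree $0$ endomorphism $\varphi$ of $F$ such that $\varphi(y_i)$ represents $\beta_{-d_i}(y_i)$. By \eqref{descend}, $\varphi$ induces $\beta_k$ for every $k\leq0$. The $y_i$ have degree at most $-2$, and in these degrees the kernel of $F\to M$ lies in $(x_0,\dots,x_n)F$. So $\varphi$ is onto by Nakayama's lemma, and thus $\varphi\in G$. By \eqref{coinvariants},
$$\fg f=\varphi(\fg f')=\fg\,\varphi(f').$$
Now apply Lemma \ref{mather}.
\end{proof}

\section{Complete intersections having the cancellation property}

In this section we show that forms of small degree can be cancelled in the Jacobian module of a very general $f$. First we need some estimates. Put
$$H(k)=\dim R_k,\qquad P(k)=H(k)-H(k-1),\qquad h=H(d-1).$$
These depend only on $n$ and the multidegree. From now on, $C$ denotes a positive constant that depends only on $n$ and may change from line to line. Let
$$A=S/(f_1,\dots,f_{r-1}),$$
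so that $A_k=R_k$ for $k<d$.

\begin{lem}\label{hilbert}
The function $P$ is nondecreasing. Moreover:
\begin{enumerate}
\item[(a)] $\big(\frac{k+1}d\big)^nh\leq H(k)\leq C\big(\frac{k+1}d\big)^{m+1}h$ for $0\leq k<d$;
\item[(b)] $P(k)\leq Ch/d$ for $k\leq nd$;
\item[(c)] $P(k)/(k+1)$ is nondecreasing for $0\leq k<d$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $R$ is Cohen--Macaulay, $P$ is the Hilbert function of a standard graded Cohen--Macaulay algebra of dimension $m$. So it is nondecreasing.

The function $H(k)$ counts the monomials of degree $k$ outside a monomial ideal. Count the pairs consisting of such a monomial and a variable dividing it, each weighted by the exponent of that variable. This gives $kH(k)\leq(k+n)H(k-1)$. Hence $H(k)/\binom{k+n}n$ is nonincreasing. The first inequality in (a) follows, and so does
$$P(nd)\leq\frac{n}{nd+n}H(nd)\leq\frac{(n+1)^n}{d}\,h,$$
which proves (b).

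The ring $A$ is free over a polynomial ring in $m+2$ linear forms. Let $\nu$ run over the degrees of a homogeneous basis. For $0\leq k<d$,
$$H(k)=\sum_{\nu\leq k}\binom{k-\nu+m+1}{m+1},\qquad P(k)=\sum_{\nu\leq k}\binom{k-\nu+m}{m}.$$
Term by term, $H(k)/\binom{k+m+1}{m+1}$ and $P(k)/(k+1)$ are nondecreasing in this range. This gives the second inequality in (a), and (c).
\end{proof}

Fix $\epsilon=1/(40n)$, assume $d\geq80n$, and put
$$l=\lfloor2\epsilon d\rfloor+1,\qquad p=P(l).$$
Then $p>0$ and $l+1\leq3\epsilon d$. So Lemma \ref{hilbert} gives
\begin{equation}\label{gap}
P(k)\leq p\quad(k\leq l),\qquad P(k)\geq6np\quad(d/2\leq k<d).
\end{equation}

\begin{defn}
We say that $f\in B$ has the cancellation property if
\begin{enumerate}
\item[(i)] $R$ is a unique factorization domain, and
\item[(ii)] multiplication $M_k\to M_{k+e}$ by any nonzero $v\in R_e$ is injective whenever $e\leq\epsilon d$ and $k+e\leq2\epsilon d$.
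\end{enumerate}
\end{defn}

\begin{prop}\label{very-general}
A very general $f\in B$ has the cancellation property.
\end{prop}
\begin{proof}
The divisor class group of $R$ is $\Pic Y/\Z\cO_Y(1)$. If $m\geq3$, it vanishes for all $f$ by the Grothendieck--Lefschetz theorem \cite[Chapter IV]{Ha}. If $m=2$, it vanishes for very general $f$ by the Noether--Lefschetz theorem \cite{De}, since $\kappa>0$. This gives (i).

Assume (i). To prove (ii) we may take $v$ prime, of degree $e\geq1$. Suppose that $t\in N_k$ is not in $J$ and that $vt=\xi f$, where $\xi$ has degree $k+e$. We claim that one of the elements
$$\theta=x_a\xi^b-x_b\xi^a$$
is not divisible by $v$. Otherwise, since $R/v$ has depth $m\geq2$, we could write $\xi=\phi\,\xi_0+v\tilde\xi$ with $\phi\in R$. This would give $t=\tilde\xi f\in J$. Fix $a,b$ with $\theta\notin(v)$.

The degrees of $v$, $\xi^0,\dots,\xi^n$ and $\theta$ are less than $d$, so we may regard them as elements of $A$. The sequence $f_r,v,\theta$ is regular on $A$. Its terms are homogeneous of positive degree, so $v,\theta$ is regular on $A$ as well. The last component of the equation $vt=\xi f$ says that $\xi(f_r)=\lambda f_r$ in $A/v$, for some $\lambda\in(A/v)_{k+e}$. In other words, $f_r$ lies in the kernel of
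$$D:S_d\to(A/v)_{d+k+e},\qquad Du=\xi(u)-\lambda u.$$

For $w\in S_{d-1}$ we have $x_aD(x_bw)-x_bD(x_aw)=\theta w$. As $\theta$ is a nonzerodivisor on $A/v$, it follows from \eqref{gap} that
$$2\operatorname{rank}D\geq\dim(A/v)_{d-1}=P(d-1)+\cdots+P(d-e)\geq6nep.$$
On the other hand, $D$ depends only on $v\in A_e$ and on the classes of $\xi^0,\dots,\xi^n,\lambda$ in $A/v$. By \eqref{gap}, $\dim A_e\leq(e+1)p$, and $\dim(A/v)_q\leq ep$ for $q\leq l$. So these data vary in a family of dimension at most
$$(e+1)p+(n+2)ep\leq(n+4)ep<3nep,$$
where we used $n\geq3$.

Consider the set of $f\in B$ for which there are $v,\xi,\lambda$ of these degrees, with $v,\theta$ regular on $A$ and $Df_r=0$. It is constructible. By the two estimates, its fiber over any $(f_1,\dots,f_{r-1})$ is not dense in $S_d$. So it lies in a proper closed subset of $B$. Only finitely many pairs $(e,k)$ occur, because $k+e+1\geq0$. This completes the proof.
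\end{proof}

\section{The Jacobian module in determinantal terms}

The equations may have very different degrees. We separate the small ones from the large ones, and compare $M$ with a module which involves only the large ones. In this section $f\in B$ is arbitrary.

Let $0<\tau\leq\epsilon/2$ be a number to be chosen in Lemma \ref{descent}, in terms of $n$ alone. The constants $C$ will not depend on $\tau$. By \emph{$d$ large} we mean larger than a bound depending on $n$ and $\tau$.

Put $j_\nu=(4n^2)^\nu\lfloor\tau d/(4n^2)^n\rfloor$. One of the $r$ disjoint open intervals $(j_\nu,j_{\nu+1})$, $0\leq\nu<r$, contains none of $d_1,\dots,d_{r-1}$. Let $j$ be its left endpoint, and let $s$ be the number of $i$ with $d_i\leq j$. For $d$ large,
\begin{equation}\label{scale}
\frac{\tau d}{2(4n^2)^n}\leq j,\qquad 4n^2j\leq\tau d,\qquad s<r,\qquad d_{s+1}\geq4n^2j.
\end{equation}
In particular, $d/j$ is bounded in terms of $n$ and $\tau$. Put $c=r-s$, and let $N^+\subset N$ be the summand generated by $y_{s+1},\dots,y_r$.

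\begin{lem}\label{matrix}
There are an integer $\sigma\geq0$, a graded map
$$\Phi:R(1-\sigma)^{m+c}\to N^+$$
with image in $J$, and nonzero homogeneous $\Delta_1,\Delta_2\in R$, with the following properties.
\begin{enumerate}
\item[(a)] The ideal of $c\times c$ minors of $\Phi$ has grade $m+1$.
\item[(b)] Put $\overline M=\operatorname{coker}\Phi$, and let $\pi:\overline M\to M$ be the natural map. Then $\Delta_1$ kills the cokernel of $\pi$, and $\Delta_2$ kills its kernel.
\item[(c)] The product $\Delta=\Delta_1\Delta_2$ has degree at most $2n^2j$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Theta$ be the Jacobian matrix of $f_1,\dots,f_s$, and put $\sigma=\sum_{i\leq s}(d_i-1)$, so that $\sigma\leq nj$. By Cramer's rule, each set of $s+1$ columns of $\Theta$ gives a vector field of degree $\sigma-1$ which kills $f_1,\dots,f_s$. Its coefficients are $s\times s$ minors of $\Theta$. (For $s=0$ these fields are the $\partial/\partial x_a$.) Let $\Xi$ be their linear span.

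Since $Y$ is smooth, at every nonzero point of the cone over $Y$ the space $\Xi$ spans the kernel of $\Theta$. This kernel has dimension $m+c+1$, and the differentials of $f_{s+1},\dots,f_r$ map it onto $\C^c$. Choose general $\xi_1,\dots,\xi_{m+c}\in\Xi$, and let $\Phi$ have columns $\xi_1f,\dots,\xi_{m+c}f$. For $\Phi$ to have rank less than $c$ at a given point of $Y$ is a condition of codimension $m+1$ on the $\xi_\nu$. As $\dim Y=m$, the minors of $\Phi$ have no common zero on $Y$. This proves (a).

Let $\Delta_1$ be a nonzero $s\times s$ minor of $\Theta$, with $\Delta_1=1$ if $s=0$. Cramer's rule gives $\Delta_1N\subset N^++J$. Next, $\xi_0,\xi_1,\dots,\xi_{m+c}$ form a basis of the kernel of $\Theta$ over the fraction field of $R$. Let $\Delta_2$ be a nonzero maximal minor of their coefficient matrix. If $\xi f\in N^+$, then $\xi$ lies in the kernel of $\Theta$, and so $\Delta_2\xi$ is an $R$-linear combination of $\xi_0,\dots,\xi_{m+c}$. Since $\xi_0f=0$, we get $\Delta_2(J\cap N^+)\subset\operatorname{im}\Phi$. This proves (b). Finally,
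$$\deg\Delta=\sigma+(m+c)\sigma+1\leq(n^2+n+1)j\leq2n^2j.\qedhere$$
\end{proof}

The grade in (a) is the largest possible for a $c\times(m+c)$ matrix. We use two classical consequences of this. First, the Buchsbaum--Rim complex is a free resolution of $\overline M$ of length $m+1$ \cite[Theorem A2.10]{Ei}. Its last term is
\begin{equation}\label{last}
E=\wedge^{m+c}\big(R(1-\sigma)^{m+c}\big)\otimes(\wedge^cN^+)^*\otimes(\Sym^{m-1}N^+)^*.
\end{equation}
Second, the annihilator of $\overline M$ equals the ideal of $c\times c$ minors of $\Phi$ \cite{BE}.

Fix a homogeneous system of parameters $z_0,\dots,z_m\in R_j$. It is a regular sequence. We write $z^I$ for a monomial in the $z_\nu$, and $|I|$ for its total exponent. For $k\leq nd/j$, there are at most $C(d/j)^m$ monomials with $|I|=k$.

\begin{lem}\label{perfect}\
\begin{enumerate}
\item[(a)] For all $q$, $\dim(\Ann\overline M)_{\kappa+q}\leq2^nH(q+nj)$.
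\item[(b)] Let $u\in\overline M_q$, and suppose that $z^Iu=0$ for all $I$ with $|I|=k$. If $q+kj\leq\kappa+3n^2j$, then $u=0$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $\sum_{i>s}d_i\geq\kappa+n+1-sj$. So the maximal minors of $\Phi$ have degree
$$c(\sigma-1)+\sum_{i>s}d_i\geq\kappa-nj.$$
There are at most $2^n$ of them, which gives (a).

For (b), it suffices by induction to treat $k=1$. Compute $\Tor^R_{m+1}(\overline M,R/(z))$ from the two resolutions. The Koszul complex identifies $u$ with an element of this group of degree $q+(m+1)j$. The Buchsbaum--Rim complex embeds the group in $E/(z)E$. By \eqref{last} and \eqref{scale}, and because $m\geq2$, the generators of $E$ have degree at least
$$-(m+c)+\sum_{i>s}d_i+(m-1)d_{s+1}>\kappa-sj+4n^2j.$$
Since $s+m+1\leq n$, a nonzero $u$ must have $q>\kappa+(4n^2-n)j$. This contradicts the hypothesis.
\end{proof}

We now return to $M$.

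\begin{cor}\label{cancel}
Suppose that $f$ has the cancellation property. Let $\kappa=kj+e$ with $0\leq e\leq\epsilon d$. If $t\in M_e$ is killed by all $z^I$ with $|I|=k$, then $t=0$.
\end{cor}
\begin{proof}
Write $\Delta_1t=\pi(u)$. Each $z^Iu$ lies in the kernel of $\pi$, so $z^I\Delta_2u=0$. This equation has degree $\kappa+\deg\Delta\leq\kappa+2n^2j$. By Lemma \ref{perfect}(b), $\Delta_2u=0$, and hence $\Delta t=0$. Since $\deg\Delta\leq\epsilon d$, we may cancel $\Delta$.
\end{proof}

\begin{cor}\label{annihilator}
Let $d$ be large, and let $W\subset M_0$ be a subspace of codimension at most $\dim N_0-\dim N_{-1}$. Then
$$\dim\{\eta\in R_{\kappa+j}:\eta W=0\}\leq C\,(j/d)^{m+1}h.$$
\end{cor}
\begin{proof}
By Lemma \ref{hilbert}(b), $\codim W\leq\sum_iP(d_i)\leq Ch/d$. For $i>s$, write $d_i=k_ij+l_i$ with $j\leq l_i<2j$. Require of $u_i\in R_{l_i}$ that the class of $z^Iu_iy_i$ lie in $W$ for all $I$ with $|I|=k_i$. This imposes at most $C(d/j)^mh/d$ linear conditions, whereas $H(l_i)\geq(j/d)^nh$. Since $d/j$ is bounded, there is a solution $u_i\neq0$ when $d$ is large.

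Suppose that $\eta W=0$. Then $z^I\Delta_2\eta u_iy_i=0$ in $\overline M$, in degree $\kappa+j+\deg\Delta_2$. By Lemma \ref{perfect}(b), $\Delta_2\eta u_iy_i=0$ in $\overline M$ for all $i>s$. Therefore
$$\eta\cdot\Delta_2\prod_{i>s}u_i\in\Ann\overline M.$$
The second factor is nonzero, is independent of $\eta$, and has degree at most $(2n^2+2n)j$. As $R$ is a domain, Lemma \ref{perfect}(a) bounds the dimension in question by
$$2^nH\big((2n^2+3n+1)j\big)\leq2^nH(4n^2j).$$
Now apply Lemma \ref{hilbert}(a).
\end{proof}

\section{From the Jacobian module to linear forms}

In this section, $f\in B$ has the cancellation property and $f'\in B$ is arbitrary. We are given linear isomorphisms
$$\alpha:R'_\kappa\to R_\kappa,\qquad\beta:M'_0\to M_0$$
such that, for all $a,b$, all $w\in R'_{\kappa-1}$ and all $t\in M'_{-1}$,
\begin{equation}\label{symmetric}
\alpha(x_aw)\,\beta(x_bt)=\alpha(x_bw)\,\beta(x_at)\quad\text{in }M_\kappa.
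\end{equation}
We will verify the hypothesis of Proposition \ref{reconstruction} in three steps.

Put
$$\Gamma=\{(\alpha(x_0w),\dots,\alpha(x_nw)):w\in R'_{\kappa-1}\}\subset R_\kappa^{\,n+1}.$$
Since $R'$ is a domain, an element $\omega\in\Gamma$ is determined by its component $\omega_0$. These components form a subspace $\Gamma_0\subset R_\kappa$ of codimension $P(\kappa)\leq Ch/d$. For a nonzero linear form $x$, put $W_x=\beta(xM'_{-1})\subset M_0$. As $M'_0/xM'_{-1}$ is a quotient of $N'_0/xN'_{-1}$, we have
\begin{equation}\label{codimW}
\codim W_x\leq\dim N_0-\dim N_{-1}\leq Ch/d.
\end{equation}

Write $\kappa=kj+e_0$ with $\epsilon d-j<e_0\leq\epsilon d$. Then $e_0\geq\epsilon d/2$, and $k\geq1$ for $d$ large.

\begin{lem}\label{descent}
If $\tau$ is small enough in terms of $n$, and $d$ is large, then there is $g=(g_0,\dots,g_n)\in R_{e_0}^{\,n+1}$ with $g_0\neq0$ such that $z^Ig\in\Gamma$ for all $I$ with $|I|=k$.
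\end{lem}
\begin{proof}
Let $Q$ be the space of $v\in R_{e_0}$ such that $z^Iv\in\Gamma_0$ whenever $|I|=k$. Its codimension is at most $C(d/j)^mh/d$. For $v\in Q$, let $\omega(z^I)\in\Gamma$ be the element whose zeroth component is $z^Iv$. It depends linearly on $v$.

For $|I|=k-1$, $0\leq\nu<\rho\leq m$ and $0\leq a\leq n$, consider
$$\eta=z_\nu\,\omega(z^Iz_\rho)_a-z_\rho\,\omega(z^Iz_\nu)_a\in R_{\kappa+j}.$$
By \eqref{symmetric}, for every $t\in M'_{-1}$,
$$\eta\,\beta(x_0t)=(z_\nu z^Iz_\rho v-z_\rho z^Iz_\nu v)\,\beta(x_at)=0.$$
So $\eta$ kills $W_{x_0}$. By Corollary \ref{annihilator}, the linear map $v\mapsto\eta$ has rank at most $C(j/d)^{m+1}h$. There are at most $C(d/j)^m$ such maps. Hence they all vanish on a subspace of $Q$ whose codimension in $R_{e_0}$ is at most
$$C(d/j)^m\,h/d+C(j/d)\,h.$$
On the other hand, $\dim R_{e_0}\geq(\epsilon/2)^nh$. We have $j/d\leq\tau$, and $C$ does not depend on $\tau$. Choose $\tau$ so that $C\tau<\frac12(\epsilon/2)^n$. For $d$ large, we also have $C(d/j)^m/d<\frac12(\epsilon/2)^n$. So there is $v\neq0$ in $Q$ for which all the $\eta$ vanish.

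For this $v$, the fraction $g_a=\omega(z^I)_a/z^I$ is the same for all $I$ with $|I|=k$. Both $z_0^kg_a$ and $z_1^kg_a$ lie in $R$, and $z_0^k,z_1^k$ is a regular sequence. So $g_a\in R_{e_0}$. Finally, $g_0=v$.
\end{proof}

This fixes $\tau$. From here on, ``$d$ large'' refers to a bound that depends on $n$ alone.

\begin{lem}\label{relation}
There are $e\leq\epsilon d$ and $g_0,\dots,g_n\in R_e$ without a common factor, with $g_0\neq0$, such that
\begin{equation}\label{g-relation}
g_a\,\beta(x_bt)=g_b\,\beta(x_at)\quad\text{in }M_e
\end{equation}
for all $a,b$ and all $t\in M'_{-1}$.
\end{lem}
\begin{proof}
Take $g$ from Lemma \ref{descent}. By \eqref{symmetric}, the element $g_a\beta(x_bt)-g_b\beta(x_at)$ of $M_{e_0}$ is killed by all $z^I$ with $|I|=k$. So it is zero, by Corollary \ref{cancel}. By the cancellation property, the $g_a$ have a greatest common divisor, and the equation survives division by it.
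\end{proof}

\begin{lem}\label{linear}
For $d$ large, $e=1$ and $g_0,\dots,g_n$ is a basis of $R_1=S_1$.
\end{lem}
\begin{proof}
Suppose that $\sum_a\lambda_ag_a=0$ for constants $\lambda_a$, not all zero. Put $x=\sum_a\lambda_ax_a$. By \eqref{g-relation}, $g_0W_x=0$, so $W_x=0$ by the cancellation property. But $\dim M_0\geq h-(n+1)^2$ and $h\geq d$, so this contradicts \eqref{codimW} for $d$ large. Thus the $g_a$ are linearly independent. In particular, $e\geq1$.

A general linear combination $v$ of the $g_a$ is prime to $g_0$. Let $\widetilde W\subset N_0$ be the preimage of $W_{x_0}$. By \eqref{codimW} and \eqref{g-relation},
$$\dim\widetilde W\geq\dim N_{-1},\qquad v\widetilde W\subset g_0N_0+J_e.$$
Consider the map $\widetilde W\to(N/g_0N)_e$ given by multiplication by $v$. Its kernel lies in $g_0N_{-e}$, because $N$ is free and $v$ is prime to $g_0$. Its image lies in the image of $J_e$, which is a quotient of $(R/g_0)_{e+1}^{\,n+1}$. By \eqref{gap}, we obtain
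$$\dim N_{-1}-\dim N_{-e}\leq(n+1)\dim(R/g_0)_{e+1}\leq(n+1)ep.$$
The summand $R(d)$ of $N$ alone contributes
$$H(d-1)-H(d-e)\geq6n(e-1)p$$
to the left side, again by \eqref{gap}, and the other summands contribute nonnegative amounts. Thus $6n(e-1)\leq(n+1)e$. This forces $e=1$.
\end{proof}

Lemmas \ref{relation} and \ref{linear}, together with Proposition \ref{reconstruction}, give

\begin{thm}\label{algebraic}
There is $d_0(n)$ such that the following holds for $d\geq d_0(n)$. If $f\in B$ has the cancellation property, $f'\in B$, and there are isomorphisms $\alpha,\beta$ satisfying \eqref{symmetric}, then $Y_f$ and $Y_{f'}$ are projectively equivalent.
\end{thm}

\section{Hodge structure vs.\ projective equivalence}

We now deduce the results of the introduction. Take $d_0(n)$ large enough for all the preceding statements.

\begin{proof}[Proof of Theorem \ref{variational}]
By Proposition \ref{very-general}, we may assume that $f$ has the cancellation property. Then $\mu_f$ is injective on $M_0$. This is the infinitesimal Torelli theorem of \cite{Pe}\cite{Us}, but it also follows from the above. Indeed, if $R_\kappa t=0$ and $0\neq w\in R_{e_0}$, then $wt=0$ by Corollary \ref{cancel}, and so $t=0$. By the hypothesis and Lemma \ref{koszul},
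$$\dim M_0=\dim\cT_f\leq\dim\cT_{f'}\leq\dim M'_0=\dim M_0.$$
So equality holds throughout, and there is a unique isomorphism $\beta:M'_0\to M_0$ with $\mu_f(\beta t)=\chi\,\mu_{f'}(t)\,\alpha^{-1}$. By Lemma \ref{periods},
$$\delta\big(\alpha(\omega)\beta(t)\big)=\chi\,\delta'(\omega t)\qquad(\omega\in R'_\kappa,\ t\in M'_0).$$
Since $\delta$ is injective and $(x_aw)(x_bt)=(x_bw)(x_at)$ in $M'_\kappa$, the relation \eqref{symmetric} holds. Now apply Theorem \ref{algebraic}.
\end{proof}

The passage to generic Torelli is standard; compare \cite{Vo}. We use the theorem of Cattani, Deligne and Kaplan \cite{CDK} in the following form. For a polarized integral variation of Hodge structure of weight $0$ on a smooth algebraic variety, the integral Hodge classes of bounded norm form an algebraic variety, finite over the base.

\begin{proof}[Proof of Theorem \ref{main}]
Apply this to the variation
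$$\Hom\big(H^m(Y_{f'})_{prim},H^m(Y_f)_{prim}\big)$$
on $B\times B$, and stratify. We obtain countably many smooth connected algebraic varieties $Z$ mapping to $B\times B$. Each carries a flat isomorphism $\gamma$ between the two pulled back variations of rational Hodge structure. Every pair $(f,f')$ with isomorphic rational Hodge structures is in the image of some $Z$.

The critical values of each first projection $Z\to B$ lie in a proper closed subset of $B$. Take $f$ outside all these subsets, and very general in the sense of Theorem \ref{variational}. Suppose that $(f,f')$ is the image of a point $\zeta\in Z$. Every $t\in V=T_fB$ lifts to a tangent vector at $\zeta$. Let $t'\in T_{f'}B$ be its second projection. Since $\gamma$ is flat and preserves the Hodge filtration along $Z$, we get
$$\mu_f(t)=\chi\,\mu_{f'}(t')\,\alpha^{-1},$$
where $\alpha$ and $\chi$ are the components of $\gamma_\zeta$ on $H^{m,0}$ and $H^{m-1,1}_{prim}$. So $\cT_f\subset\chi\,\cT_{f'}\,\alpha^{-1}$, and Theorem \ref{variational} applies.
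\end{proof}

\begin{proof}[Proof of Corollary \ref{degree-one}]
All isomorphisms of polarized integral Hodge structures have the same norm, and being an isometry is a locally constant condition on a flat homomorphism. So by \cite{CDK}, the pairs $(f,f')$ which admit such an isomorphism form a closed algebraic subset of $B\times B$. Remove from it the constructible set of projectively equivalent pairs, and project to the first factor. The image is constructible, and by Theorem \ref{main} it contains no very general point. Hence it is not dense, and we take $B^0$ to be the complement of its closure.
\end{proof}

\end{document}
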